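# An effective unit theorem for finitely generated rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that computes generators and relations for the unit group of any finitely generated domain, and more generally of any finitely generated reduced commutative ring. This solves a problem pointed out by Evertse and Győry. For normal domains of characteristic zero we also bound the degree and the height of a system of generators.

As an application, we show that it is decidable whether an ideal of a finitely generated domain is principal.

The estimates come from local bounds at a single point of the associated variety, combined with height estimates on the Jacobian of a curve through that point.

**Contents.** Introduction · 1. Heights and sizes · 2. Local estimates on an étale chart · 3. Units on a curve · 4. An effective unit theorem · 5. Algorithms

## Introduction

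Dirichlet's unit theorem was extended by Roquette [Roq] in the following form:

> *If a domain $A$ is finitely generated as a ring, then its unit group $A^*$ is finitely generated.*

The usual proof embeds $A^*$, modulo constants, in a lattice of divisors at infinity. It does not determine the image, and so it does not produce generators. In their work on unit equations, Evertse and Győry observe that no general algorithm for this task is known [EG1, §1], and they have to arrange their arguments so as to avoid it. Our first result supplies such an algorithm. All rings are commutative.

**Theorem 1.** *There is an algorithm which, given a finite presentation of a ring $R$, computes*

- *units $u_1,\dots,u_l$ such that $R^*=\langle u_1,\dots,u_l\rangle\cdot(1+\operatorname{nil}R)$,*
- *a basis of the multiplicative relations among them.*

*In particular, it computes a presentation of $R^*$ when $R$ is reduced.*

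Earlier algorithms deal with special classes of rings. The case of rings of integers and $S$-integers is classical, see [Len], [EG2]. Faccin, de Graaf and Plesken [FGP] treated reduced orders, and Kreuzer and Walsh [KW] all rings that are finitely generated as $\mathbb Z$-modules. On the geometric side, the units of a smooth curve over a number field correspond to relations in its Jacobian, to which Masser's estimates [Mas] apply. Chen, Vemulapalli and Zhang [CVZ] gave practical methods for curves of low genus. In an arbitrary finitely generated ring, Noskov [Nos] showed how to find the relations among *given* units.

Theorem 1 rests on an explicit estimate. The *height* $h(f)$ of an integer polynomial is the logarithm of the largest absolute value of a coefficient, and its *size* is $\max\{1,\deg f,h(f)\}$. Consider a domain of characteristic zero

$$A=\mathbb Z[Z_1,\dots,Z_r]/(f_1,\dots,f_m),\qquad \deg f_i\le d,\quad h(f_i)\le h,\qquad r,d,h\ge2. \tag{1}$$

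Let $K$ be its fraction field and $\tilde A$ its integral closure in $K$. An element of $K$ has *size at most $\sigma$* if it is represented by a quotient of two integer polynomials of size at most $\sigma$.

**Theorem 2.** *There is an absolute constant $c$ such that, for every domain as in (1),*

- *$\tilde A^*$ is generated by elements of size at most $\exp((rd)^{cr}h)$,*
- *if $A$ is normal, these elements and their inverses are represented by polynomials of size at most $\exp((rd)^{cr}h)$.*

Even for real quadratic fields, the known bounds are exponential in $h$. When constants are disregarded, the dependence on $h$ becomes polynomial. Let $k$ be the algebraic closure of $\mathbb Q$ in $K$.

**Theorem 3.** *The free abelian group $(\tilde A\otimes\mathbb Q)^*/k^*$ has a basis represented by at most $(rd)^{cr}$ elements of size at most $h^{(rd)^{cr}}$, where $c$ is an absolute constant.*

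The height cannot be removed from this estimate, even if one only asks for degrees. Take the point $P=(3,5)$ of infinite order on $y^2=x^3-2$. For $N\ge2$ write $x(NP)=a/b$, and set

$$A=\mathbb Z[x,y,w]/\bigl(y^2-x^3+2,\ w(x-3)(bx-a)-1\bigr).$$

Here $h=O(N^2)$. The orders of the units of $A\otimes\mathbb Q$ at $P,-P,NP,-NP$ are exactly the integer solutions of $(m_1-m_2)+N(m_3-m_4)=0$. Some generator has $m_3\ne m_4$, and its degree as a function on the curve is then at least $N/2$.

Theorem 1 has the following consequence.

**Corollary 4.** *There are algorithms which, given a finitely generated domain $A$,*

- *decide whether a given ideal is principal, and if so find a generator,*
- *compute the relations in $\operatorname{Pic}A$ among finitely many given invertible ideals.*

The main step is to bound the pole orders of a system of generators. We restrict the units to a curve, where the Diophantine estimates of Masser, Bosser–Gaudron and Gaudron–Rémond apply. The units of the curve that extend to the variety are singled out by linear conditions of topological origin. The trace formula and local estimates at one point then turn the bound for the poles into a bound for the size.

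Like Evertse and Győry, we work on a localization of $A$ with a primitive element. We construct it from the Chow form, using height estimates of Krick, Pardo and Sombra [KPS]. This keeps the exponents singly exponential in $r$. For non-normal rings and in positive characteristic we obtain an algorithm, but no closed formula for a bound.

Chapter 1 collects the facts on heights that we need. Chapter 2 contains the local estimates, and Chapter 3 treats the curve. In Chapter 4 we prove Theorems 2 and 3, and in Chapter 5 we prove Theorem 1 and Corollary 4.

## 1. Heights and sizes

In Chapters 1–4, $A$ is as in (1) and $\Delta:=(rd)^r$. The constants implied by $O(\cdot)$ are absolute unless a subscript indicates otherwise.

### 1.1. Linear algebra

The absolute values of a number field $L$ are normalized to extend those of $\mathbb Q$. A sum $\sum_v$ over the places of $L$ always carries the weights $[L_v:\mathbb Q_v]/[L:\mathbb Q]$. The height of a finite set $\mathcal A\subset L$ is $\sum_v\log\max\{1,\max_{\alpha\in\mathcal A}|\alpha|_v\}$. The height of a polynomial or of a linear equation is that of its set of coefficients. We use freely the standard estimates for sums, products, factors, roots and determinants; see [KPS, §1.1] and [BB, §3]. Integer vectors carry the maximum norm.

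**Lemma 1.1.**

1. *Consider homogeneous linear equations in $N$ unknowns, each of height at most $H$. Their solution space is spanned by vectors of height at most $N(H+\log N)$. These may be taken integral if the equations are rational.*
2. *If $\Lambda\subset\mathbb Z^N$ has a subgroup of finite index generated by vectors of norm at most $S$, then $\Lambda$ has a basis of norm at most $NS$.*
3. *Let $\Lambda\subset\mathbb Z^N$ be generated by vectors of norm at most $S$, and let $W\subset\mathbb Q^N$ be defined by integer equations with coefficients bounded by $S$. Then $\Lambda\cap W$ has a basis of norm at most $(2NS)^{O(N)}$.*

*Proof.–* Part 1 is Cramer's rule, after clearing denominators in each equation in the rational case.

For part 2, choose a maximal independent family among the generators. Then $\Lambda$ has a basis that is triangular with respect to this family, with coordinates in $[0,1]$.

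For part 3, choose such a family again and apply part 1 to the coefficients of its linear combinations lying in $W$. Then apply part 2. ∎

### 1.2. The divisor of an element of bounded size

Let $V\subset\mathbb A^r_{\mathbb Q}$ be the variety defined by the $f_i$, with dimension $q$ and degree $n$. Let $h(V)$ be the Faltings height of its projective closure. The Bézout inequality and its arithmetic version [KPS, §2.2.2] give

$$n\le d^r\le\Delta,\qquad h(V)\le rd^r\,(h+2\log(r+1))\le\Delta^{O(1)}h. \tag{1.1}$$

The primitive integer Chow form of $V$ also has height at most $\Delta^{O(1)}h$ [KPS, §§1.1.1, 1.2.4].

The letter $\mathfrak p$ will denote a height one prime of $\tilde A$. If $\mathfrak p\cap\mathbb Z=0$, we call it *horizontal* and set $w(\mathfrak p)=1$. If it contains a prime number $p$, we call it *vertical* and set $w(\mathfrak p)=\log p$.

**Lemma 1.2.** *If $u\in K^*$ has size at most $\sigma$, then $\sum_{\mathfrak p}|\operatorname{ord}_{\mathfrak p}u|\,w(\mathfrak p)\le\Delta^{O(1)}h\sigma$.*

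*Proof.–* We may assume that $u$ is represented by a polynomial $G$. Its homogenization cuts out an effective cycle $\mathcal Z$ on the closure of $\operatorname{Spec}A$ in $\mathbb P^r_{\mathbb Z}$. By [BGS, Prop. 3.2.1], the Faltings height of $\mathcal Z$ is at most

$$h(V)\deg G+n\,(h(G)+\log(r+1)\deg G).$$

The horizontal components have non-negative height, and their degrees, counted with multiplicity, add up to at most $n\deg G$. A component above $p$ has height at least $\log p$. Finally, each $\mathfrak p$ lies above a height one prime $\mathfrak q$ of $A$, and the multiplicity of $\mathfrak q$ in $\mathcal Z$ is at least $\sum_{\mathfrak p\mid\mathfrak q}\operatorname{ord}_{\mathfrak p}u$ [Ful, Ex. 1.2.3]. ∎

### 1.3. Number fields

We need the following weak form of the classical estimates for class numbers, regulators and fundamental units [EG2, §§1.5, 4.3].

**Lemma 1.3.** *Let $k$ be a number field of degree at most $n$. There is a number $E\le(2n|\operatorname{disc}k|)^{O(n)}$ such that*

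- *the class number of $k$ is at most $E$,*
- *$\mathcal O_k^*$ is generated by elements of height at most $E$,*
- *every $c\in k^*$ can be multiplied by a unit of $\mathcal O_k$ so that its height is at most $E+\sum_{\mathfrak l}|\operatorname{ord}_{\mathfrak l}c|\log\mathrm N\mathfrak l$, where $\mathfrak l$ runs over the maximal ideals of $\mathcal O_k$.*

## 2. Local estimates on an étale chart

In this chapter we present an open subset of $V$ as an unramified covering. We then show that, up to a constant factor, the size of a unit is controlled by its poles.

### 2.1. Coordinates in general position

**Lemma 2.1.** *There are an integer $a\ne0$ and elements $t_1,\dots,t_q,y\in A$, given by integer affine forms, such that*

- *$A[1/a]$ is finite over the polynomial ring $\mathbb Z[1/a][t]$, and $K=\mathbb Q(t,y)$,*
- *the minimal polynomial $F\in\mathbb Z[t,Y]$ of $y$ is monic of degree $n$ in $Y$ and has total degree $n$,*
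- *the product $\delta\in\mathbb Z[t]$ of the distinct non-constant irreducible factors of $\operatorname{disc}_YF$ satisfies $\deg\delta\le n^2$ and $\delta(0)\ne0$,*
- *if $q\ge1$, the polynomial $\delta(x,0,\dots,0)$ has $\deg\delta$ distinct roots,*
- *$a$, $F$, $\delta$ and the affine forms have height at most $\Delta^{O(1)}h$.*

*Proof.–* Evaluate the primitive Chow form at $\ell_0-T_0,\dots,\ell_q-T_q$, where the $\ell_i$ are generic affine forms. This gives the characteristic polynomial $\mathcal P$ of [KPS, §2.3.1]. It is irreducible over $\mathbb Q$ and vanishes on $V$ when $T_i=\ell_i$. Its total degree in $T$ and its degree in $T_0$ are both $n$. Its leading coefficient $a$ in $T_0$ depends only on $\ell_1,\dots,\ell_q$, and is non-zero exactly when these forms have no common zero on the part at infinity of $V$.

Give the forms integer coefficients of absolute value $O(n^2)$, in such a way that $a\operatorname{disc}_{T_0}\mathcal P$ remains non-zero. Set $t_i=\ell_i$. Replacing $\ell_0$ by each coordinate in turn shows that $A[1/a]$ is finite over $\mathbb Z[1/a][t]$.

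The specialized $\mathcal P$ is squarefree, and its zero set is the image of $V$. Hence it is irreducible over $\mathbb Q$. As $[K:\mathbb Q(t)]\le n$, the element $y=a\ell_0$ is primitive, with minimal polynomial $F=a^{n-1}\mathcal P(Y/a,t)$.

Suppose $q\ge1$. For general $t^0$ and $b=(1,b_2,\dots,b_q)$, the polynomial $\delta(t^0+xb)$ has $\deg\delta$ distinct non-zero roots. This is the non-vanishing of a polynomial of degree $O(n^4)$ in $(t^0,b)$, so it holds for some integer vectors of norm $O(n^4)$. A unimodular affine change of the $t_i$ makes this line the first axis and $t^0$ the origin. The height bounds follow from the bound for the Chow form. ∎

Set

$$B:=\mathbb Q[t,y,1/\delta],\qquad U:=\operatorname{Spec}B.$$

The ring $B$ is finite étale over $\mathbb Q[t,1/\delta]$, hence normal. Therefore $B=(\tilde A\otimes\mathbb Q)[1/\delta]$, and $U$ is smooth and geometrically integral over $k$.

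Fix a root $y_0\in\mathbb C$ of $F(0,Y)$. Set $P_0:=(0,y_0)$ and $L:=\mathbb Q(y_0)$. Taylor expansion at $P_0$ is an injection $B\to L[[t]]$, written $u\mapsto u(t)$. It embeds $k$ in $L\subset\mathbb C$, and we set $U_{\mathbb C}:=U\times_k\mathbb C$. Since $F(0,Y)$ is monic and squarefree,

$$[k:\mathbb Q]\le[L:\mathbb Q]\le n,\qquad \log|\operatorname{disc}k|\le\log|\operatorname{disc}F(0,Y)|\le\Delta^{O(1)}h. \tag{2.1}$$

### 2.2. Expansions at the base point

Write

$$F(t,y_0+Y)/F_Y(P_0)=Y-R(t,Y).$$

Every monomial $t^\alpha Y^j$ of $R$ has $|\alpha|\ge1$ or $j\ge2$. For a finite place $v$ of $L$, let $\mathcal O_v$ be the valuation ring of $L_v$.

**Lemma 2.2.** *There are radii $0<\rho_v\le1$, almost all equal to $1$, with $\sum_v\log(1/\rho_v)\le\Delta^{O(1)}h$ and the following properties.*

- *For $v$ finite, $\rho_v=|\lambda|_v^2$ for some $\lambda\in\mathcal O_v$ such that $R(\lambda^2t,\lambda Y)/\lambda$, $y(\lambda^2t)$ and $\delta(\lambda^2t)/\delta(0)$ have coefficients in $\mathcal O_v$.*
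- *For $v$ archimedean, $y(t)$ converges on the polydisc $|t_i|<\rho_v$. There $|y(t)-y_0|\le1$ and $\delta(t)\ne0$.*

*Proof.–* Let $M_v$ be the maximum of $1$ and the absolute values of the coefficients of $R$ and $\delta/\delta(0)$. Then $\sum_v\log M_v\le\Delta^{O(1)}h$.

For $v$ finite, take $|\lambda|_v=1/M_v$. The substitution multiplies the coefficient of $t^\alpha Y^j$ in $R$ by $\lambda^{2|\alpha|+j-1}$, whose exponent is positive. So $R(\lambda^2t,\lambda Y)/\lambda$ is integral, and the same argument applies to $\delta$. The formal implicit function theorem gives $y(\lambda^2t)\in y_0+\lambda\mathcal O_v[[t]]$, and $y_0$ is an algebraic integer.

For $v$ archimedean, take $\lambda=1/(8M_v)$ and $\rho_v=\lambda^2/(q+1)$. Then $\sum_{\alpha\ne0}\rho_v^{|\alpha|}\le2\lambda^2$. For $t$ in the polydisc and $|Y|=\lambda$ we obtain

$$|R(t,Y)|\le\frac{3M_v\lambda^2}{1-\lambda}<\lambda,\qquad |\delta(t)/\delta(0)-1|\le2M_v\lambda^2<1.$$

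By Rouché's theorem, $Y-R(t,Y)$ has exactly one root with $|Y|<\lambda$. This root is holomorphic in $t$ and equals $y(t)-y_0$. ∎

### 2.3. The size of a unit with bounded poles

For $w\in K$, let $\deg w$ be the maximum of $-v(w)$ over the extensions $v$ to $K$ of the valuation $-\deg$ of $\mathbb Q(t)$. We have $\deg y\le1$. Euler's trace formula reads

$$F_Y(t,y)\,w=G(t,y),\qquad G(t,Y):=\operatorname{Tr}_{K/\mathbb Q(t)}\Bigl(w\,\frac{F(t,Y)}{Y-y}\Bigr). \tag{2.2}$$

If $w$ is integral over $\mathbb Q[t]$, then $G$ is a polynomial with $\deg_YG<n$ and $\deg G\le\deg w+n-1$.

For $N\ge1$ set $D_N:=\delta^NF_Y$ and $T_N:=(n^2+1)N+n$. Then $\deg D_N\le T_N$ and $D_N(t,y)\in B^*$. We say that $u\in B$ *has level $N$* if

$$D_N(t,y)\,u=G(t,y)\quad\text{for some }G\in\mathbb Q[t,Y]\text{ with }\deg_YG<n,\ \deg G\le T_N.$$

By (2.2), the elements of $k$ have level $1$.

**Main Lemma 2.3.**

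1. *If $u\in B^*$ has level $N$, then $cu$ has size at most $(\Delta N)^{O(r)}h$ for some $c\in k^*$.*
2. *Every $c\in k^*$ has size at most $\Delta^{O(r)}(h+h(c))$.*

*Proof.–* Write $T=T_N$, $D=D_N$ and $u=G(t,y)/D(t,y)$. For $b\in\mathbb C^q$, the branch $\zeta\mapsto(\zeta,y(\zeta b))$ lies on an irreducible plane curve of degree at most $n$. Bézout's theorem gives:

> $(*)$ A polynomial of degree at most $T$, evaluated at $(\zeta b,y(\zeta b))$, either vanishes identically or has at most $nT$ zeros, counted with multiplicity.

We first bound the coefficients of $\varphi:=u(t)/u(P_0)=\sum\varphi_\alpha t^\alpha$.

Let $v$ be finite. By Lemma 2.2, both $\varphi(\lambda^2t)$ and its inverse have bounded coefficients. The Gauss norm is multiplicative on such series, and both have constant term $1$. Hence both have norm $1$, and

$$|\varphi_\alpha|_v\le\rho_v^{-|\alpha|}. \tag{2.3}$$

Let $v$ be archimedean. Then $\varphi$ is holomorphic and has no zero on the polydisc. For $\max|b_i|\le\rho_v$ and $|\zeta|<1$, set $\psi(\zeta)=\log\varphi(\zeta b)$, with $\psi(0)=0$. If $\psi$ is not constant, applying $(*)$ to the polynomials $G-\beta D$ shows that $e^\psi$ takes each value at most $nT$ times. So the image of $\psi$ contains no disc of radius greater than $\pi nT$. Bloch's theorem then gives $|\psi'(\zeta)|=O(nT)$ for $|\zeta|\le1/2$. By Cauchy's inequalities,

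$$|\varphi_\alpha|_v\le e^{O(nT)}(2/\rho_v)^{|\alpha|}. \tag{2.4}$$

Now consider the $\mathbb Q$-linear system

$$G'(t,y(t))\equiv\beta\,D(t,y(t))\,\varphi(t)\pmod{(t)^{nT+1}}. \tag{2.5}$$

The unknowns are $G'\in\mathbb Q[t,Y]$, with $\deg_YG'<n$ and $\deg G'\le T$, and $\beta\in L$, written in the basis of powers of $y_0$. One non-zero solution is $(G,u(P_0))$.

For any solution, $(*)$ applied to $G'-(\beta/u(P_0))G$ shows that (2.5) is an equality. Thus $c:=G'(t,y)/G(t,y)\in B$ has the constant expansion $\beta/u(P_0)$. It is therefore algebraic, and $c\in k$. Moreover, $c=0$ forces $\beta=0$ and $G'=0$. So every non-zero solution gives $cu=G'(t,y)/D(t,y)$ with $c\in k^*$.

By Lemma 2.2, (2.3) and (2.4), each equation of (2.5) has height at most $\Delta^{O(1)}Th$. Multiplying by powers of $y_0$ and taking traces yields an equivalent rational system with a bound of the same form. There are at most $(T+1)^{q+1}+n$ unknowns. Lemma 1.1 gives a non-zero integer solution of height at most $(\Delta N)^{O(r)}h$. Substituting the affine forms for $t$ and $y$ proves part 1.

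For part 2, take $u=c$ and $N=1$. In (2.5), replace $\varphi$ by the constant $c$ and restrict $\beta$ to $\mathbb Q$. The pair $(G,1)$ is a solution, and every non-zero solution gives $c=G'(t,y)/(\beta D(t,y))$. We conclude in the same way. ∎

## 3. Units on a curve

In this chapter $q\ge1$. We bound the divisors of a system of units on the part of $U$ above the first coordinate axis.

### 3.1. Transversal lines

Let $\Sigma\subset\mathbb P^q(\mathbb C)$ be the union of $\{\delta=0\}$ and the hyperplane at infinity. Then $U_{\mathbb C}$ is a connected finite covering of $\mathbb P^q\setminus\Sigma$. Call a line *transversal* if it meets $\Sigma$ in exactly $\deg\delta+1$ points. The first axis is transversal.

Let $C\subset U_{\mathbb C}$ be the preimage of this axis and $X$ its smooth completion. Both are defined over $k$. Let $P_1,\dots,P_s$ be the points of $X\setminus C$, and let $\gamma_i$ be a small positive loop around $P_i$.

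By Zariski's theorem [Dim, Ch. 4], the inclusion of a general line section of $\mathbb P^q\setminus\Sigma$ is surjective on $\pi_1$. For $q\ge2$, that of a general plane section is bijective on $\pi_1$. The transversal lines form a connected family, over which the punctured lines and their preimages are topologically locally trivial. Consequently:

- **(Z1)** The preimage $C'$ of any transversal line is connected, and $H_1(C',\mathbb Z)\to H_1(U_{\mathbb C},\mathbb Z)$ is onto.
- **(Z2)** Up to order, the small loops around the punctures of $C'$ have the same classes in $H_1(U_{\mathbb C},\mathbb Z)$ as $\gamma_1,\dots,\gamma_s$.

Write $x=t_1$. The curve $C$ has the plane equation $\Psi(x,Y)=0$, where $\Psi$ is an absolutely irreducible factor of $F(x,0,\dots,0,Y)$, monic in $Y$. Its total degree $\nu\le n$ equals its degree in $Y$, and $h(\Psi)\le\Delta^{O(1)}h$. The genus $g$ of $X$ is at most $n^2$, and $s\le n(n^2+1)$.

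### 3.2. Estimates on the Jacobian

Assume $g\ge1$. Let $J$ be the Jacobian of $X$ and $h_F(J)$ its stable Faltings height. Let $\hat h$ be the Néron–Tate height attached to $\Theta+[-1]^*\Theta$. The first estimate is an instance of Bost's slope method [Bos].

**Lemma 3.1.** $h_F(J)\le\Delta^{O(1)}h$.

*Proof.–* Choose a basis of the regular differentials on $X$ over $L$ with expansions at $P_0$ of the form

$$\omega_i=(x^{j_i}+\text{higher terms})\,dx,\qquad j_1<\dots<j_g\le2g-2.$$

Set $\alpha=\omega_1\wedge\dots\wedge\omega_g$. Then $h_F(J)\le-\sum_v\log\|\alpha\|_v$. The norms come from the Néron model at the finite places and from integration at the others.

Let $v$ be finite, and put $x=\lambda^2x'$. The $\mathcal O_v$-scheme

$$Y=R(\lambda^2x',0,\dots,0,\lambda Y)/\lambda$$

is smooth along the section $(0,0)$. The component of its smooth locus containing this section has as generic fibre an open subset of $X_{L_v}$. By the Néron mapping property, the Abel–Jacobi map extends to this component. So the differentials of the Néron model have expansions in $\mathcal O_v[[x']]\,dx'$, and their coefficient of $x^jdx$ is bounded by $\rho_v^{-j-1}$. Taking the determinant of the coefficients of orders $j_1,\dots,j_g$ gives $\|\alpha\|_v\ge\rho_v^{2g^2}$.

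Let $v$ be archimedean. Up to a factor $e^{O(g)}$, $\|\alpha\|_v^2$ is the Gram determinant of the $\omega_i$ for the $L^2$ product. It can only decrease if we integrate over the disc $|x|<\rho_v$ of Lemma 2.2. On this disc the forms $x^jdx$ are orthogonal, so the Cauchy–Binet formula gives

$$\|\alpha\|_v^2\ge e^{-O(g)}\prod_i\frac{\rho_v^{2j_i+2}}{j_i+1}.$$

Summing over $v$ proves the lemma. ∎

**Lemma 3.2.** $\hat h(P_i-P_j)\le\Delta^{O(1)}h$ *for* $1\le i,j\le s$.

*Proof.–* Let $H$ be the polar divisor of $x$, of degree $\nu$. For $Q\in X(\overline{\mathbb Q})$ set $\|Q\|=\hat h(\nu Q-H)^{1/2}$. Then $\|Q\|^2$ is a Weil height for a divisor of degree $2g\nu^2$. With the convention $h(\infty)=0$, it follows that

$$\|Q\|^2\le(2g\nu+1)\,h(x(Q))+O_X(1). \tag{3.1}$$

The constant depending on $X$ will disappear in a limit.

Let $P$ be one of the $P_i$, and let $e$ be the ramification index of $x$ at $P$. We use a uniformizer $\tau$ at $P$ such that

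- $x=x(P)+\tau^e$ and $y=\sum_{j\ge0}b_j\tau^j$, if $x(P)\ne\infty$;
- $x=\tau^{-e}$ and $y/x=\sum_{j\ge0}b_j\tau^j$, otherwise.

In the first case $x(P)$ is a root of $\delta(x,0,\dots,0)$, so its height is at most $\Delta^{O(1)}h$. Apply the quantitative Eisenstein theorem [BB, §6] to $\Psi(x(P)+x,Y)$ or to $x^\nu\Psi(1/x,Y/x)$. For a polynomial of degree $\nu$ and height $h_0$, separable in $Y$, it provides numbers $A_v,A'_v\ge1$ with

$$|b_j|_v\le A'_vA_v^j,\qquad \sum_v\log(A_vA'_v)=O(\nu h_0+\nu^2).$$

In our case the last quantity is at most $\Delta^{O(1)}h$.

Set $g_0=(\nu-1)(\nu-2)/2$, and let $M$ be a large integer. The polynomials $G(x,Y)$ with $\deg G\le M$ and $\deg_YG<\nu$ form a subspace of $H^0(X,MH)$ of dimension $\nu M+1-g_0$. Hence there is such a $G\ne0$ with

$$\operatorname{div}G+MH=(\nu M-g_0)P+Q_1+\dots+Q_{g_0}.$$

The vanishing conditions at $P$ are linear equations of height at most $\Delta^{O(1)}hM$. By Lemma 1.1 we may take $h(G)\le\Delta^{O(1)}hM^2$. Each finite $x(Q_j)$ is a root of the non-zero polynomial $\operatorname{Res}_Y(\Psi,G)$, so also $h(x(Q_j))\le\Delta^{O(1)}hM^2$.

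In $J$ we have $(\nu M-g_0)(\nu P-H)=-\sum_j(\nu Q_j-H)$. By (3.1),

$$(\nu M-g_0)\,\|P\|\le g_0\bigl(\Delta^{O(1)}hM^2+O_X(1)\bigr)^{1/2}.$$

Dividing by $M$ and letting $M\to\infty$ gives $\|P\|^2\le\Delta^{O(1)}h$. The lemma follows from the triangle inequality. ∎

### 3.3. Relations among the punctures

We use three results on an abelian variety $J$ of dimension $g\ge1$ over a number field $L'$, with a Néron–Tate height attached to an ample symmetric line bundle. Set $\Omega=2g[L':\mathbb Q]\max\{1,h_F(J)\}$. The first two are weak forms of the explicit published bounds.

- The order $\omega$ of $J(L')_{\rm tors}$ is at most $\Omega^{(2g)^{O(1)}}$ (Gaudron–Rémond [GR]).
- Every non-torsion point of $J(L')$ has height at least $\eta:=\Omega^{-(2g)^{O(1)}}$ (Bosser–Gaudron [BG]).
- If $l$ points of $J(L')$ have height at most $H\ge\eta$, their relations are generated by vectors of norm at most $l^{l-1}\omega(H/\eta)^{(l-1)/2}$ (Masser [Mas, Thm. A]).

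**Proposition 3.3.** *The lattice $\Lambda_C:=\{m\in\mathbb Z^s:\sum m_iP_i\text{ is principal}\}$ is generated by vectors of norm at most $h^{\Delta^{O(1)}}$.*

*Proof.–* This is clear if $g=0$ or $s=1$. Otherwise, the $P_i$ are rational over an extension $L'$ of $L$ with $[L':\mathbb Q]\le n\cdot s!$. By Lemma 3.1, both $\omega$ and $1/\eta$ are at most $h^{\Delta^{O(1)}}$. We apply Masser's bound to the points $P_i-P_s$ for $i<s$, using Lemma 3.2. ∎

## 4. An effective unit theorem

We first determine which units of $C$ extend to $U$, and deduce an estimate for $B^*$. We then impose the conditions at the height one primes of $\tilde A$.

### 4.1. From the curve to the variety

Assume $q\ge1$. For a unit $u$ on $U_{\mathbb C}$, define $\mu(u)\in\mathbb Z^s$ by

$$\mu(u)_i:=\operatorname{ord}_{P_i}(u|_C)=\frac1{2\pi\sqrt{-1}}\int_{\gamma_i}\frac{du}u.$$

**Lemma 4.1.** *The kernel of $\mu$ is $\mathbb C^*$. If $u\in B^*$ and $\mu(u)$ has norm at most $N$, where $N\ge1$, then $u$ has level $N$.*

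*Proof.–* By (Z2), the orders of $u$ at the punctures are the same above every transversal line. If they all vanish, then by (Z1) $u$ equals $u(P_0)$ above every transversal line through the origin. So $u$ is constant.

Now let the orders be bounded by $N$, and set $w=\delta^Nu$. Above a transversal line with affine parameter $x$, the function $w$ has poles only over $x=\infty$. Their orders are at most those of $x^{(n^2+1)N}$. Consider the $j$-th elementary symmetric function of the conjugates of $w$ over $k(t)$. It restricts on a general line to a polynomial of degree at most $j(n^2+1)N$, so it is itself such a polynomial. Thus $w$ is integral over $\mathbb Q[t]$ and $\deg w\le(n^2+1)N$. We conclude by (2.2). ∎

Set

$$W:=\{(\xi(\gamma_1),\dots,\xi(\gamma_s)):\xi\in H^1(U_{\mathbb C},\mathbb Q)\}\subset\mathbb Q^s.$$

**Lemma 4.2.** *The image of $\mu$ is $\Lambda_C\cap W$.*

*Proof.–* The image is clearly contained in $\Lambda_C\cap W$. Conversely, let $m\in\Lambda_C\cap W$. Choose a class $\xi$ with purely imaginary periods such that $\xi(\gamma_i)=2\pi\sqrt{-1}\,m_i$.

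Let $\overline U$ be a smooth projective compactification of $U_{\mathbb C}$ whose boundary has simple normal crossings. By [Del, §3.2], the logarithmic 1-forms on $\overline U$ are closed, and $\xi$ is the class of $\eta_0+\bar\omega$ with $\eta_0$ logarithmic and $\omega$ holomorphic on $\overline U$. The logarithmic form $\eta:=\eta_0+\omega$ has class $\xi+\omega-\bar\omega$, so its periods are purely imaginary.

The inclusion of $C$ extends to a map $X\to\overline U$, under which the $\gamma_i$ bound discs. Hence the pull-back of $\eta$ to $X$ has at most simple poles, with residue $m_i$ at $P_i$. Let $f$ be a function on $X$ with divisor $\sum m_iP_i$. Then $\eta|_X-df/f$ is holomorphic with purely imaginary periods, and is therefore zero.

By (Z1), all periods of $\eta$ on $U_{\mathbb C}$ now lie in $2\pi\sqrt{-1}\,\mathbb Z$. So $u=\exp\int\eta$ is a single-valued function without zeros. As $\eta$ is logarithmic with integer residues, $u$ is meromorphic on $\overline U$, hence rational. It is a unit with $\mu(u)=m$. ∎

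**Lemma 4.3.** *The space $W$ is defined by integer equations with coefficients bounded by $\exp(\Delta^{O(1)})$.*

*Proof.–* The equations of $W$ are the relations among the $\gamma_i$ in $H_1(U_{\mathbb C},\mathbb Q)$. If $q>2$, we restrict the covering to a general plane and replace $C$ by the preimage of a general line in that plane. By Zariski's theorem and (Z2), this changes the relations only by a permutation. So we may assume $q\le2$, now with equations over $\mathbb C$.

Embed $U_{\mathbb C}$ as a closed subset of $\mathbb C^4=\mathbb R^8$ by $(t,y,1/\delta)$. For small $\varepsilon$, the $\gamma_i$ are represented by the components of

$$C\cap(\{|\delta|=\varepsilon\}\cup\{|x|=1/\varepsilon\}).$$

The intersection of $U_{\mathbb C}$ with a sufficiently large closed ball contains these circles and is a deformation retract of $U_{\mathbb C}$.

We thus have a pair of compact semialgebraic sets in $\mathbb R^8$, described by $O(1)$ polynomials of degree $\Delta^{O(1)}$. Whatever their coefficients, such a pair has a triangulation with $\Delta^{O(1)}$ simplices [BPR, §§5.7, 11.1]. The simplicial equation $\sum b_i\gamma_i=\partial z$ is a linear system in $\Delta^{O(1)}$ unknowns with coefficients $0,\pm1$. Lemma 1.1 completes the proof. ∎

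**Proposition 4.4.** *For every $q\ge0$, the group $B^*/k^*$ is free, with a basis $u_1,\dots,u_l$ such that $l\le\Delta^{O(1)}$ and each $u_i$ has size at most $h^{\Delta^{O(1)}}$.*

*Proof.–* If $q=0$, then $B=k$. So let $q\ge1$.

The group $\operatorname{Aut}(\mathbb C/k)$ permutes the $P_i$, and $\mu$ is equivariant. If $\mu(u)$ is invariant, Lemma 4.1 shows that the line $\mathbb Cu\subset B\otimes_k\mathbb C$ is stable. It is then spanned by an element of $B$, which is necessarily a unit.

By Lemma 4.2, $\mu$ therefore identifies $B^*/k^*$ with the vectors of $\Lambda_C\cap W$ whose coordinates are constant on orbits. By Proposition 3.3 and Lemmas 4.3 and 1.1, this lattice has a basis of norm at most $h^{\Delta^{O(1)}}$. We conclude by Lemma 4.1 and Main Lemma 2.3. ∎

### 4.2. Proof of Theorems 2 and 3

For $b\in\mathbb Z^l$ write $u^b=\prod u_i^{b_i}$. Every element of $B^*$ is uniquely of the form $cu^b$ with $c\in k^*$. By Proposition 4.4 and Lemma 1.2,

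$$\operatorname{size}(u^b)\le(1+|b|)\,h^{\Delta^{O(1)}},\qquad \sum_{\mathfrak p}|\operatorname{ord}_{\mathfrak p}u_i|\,w(\mathfrak p)\le h^{\Delta^{O(1)}}. \tag{4.1}$$

*Proof of Theorem 3.–* The element $cu^b$ is a unit of $\tilde A\otimes\mathbb Q$ exactly when $\sum_ib_i\operatorname{ord}_{\mathfrak p}u_i=0$ for every horizontal $\mathfrak p$. The result follows from (4.1) and Lemma 1.1. ∎

*Proof of Theorem 2.–* In this proof, *bounded* means at most $\exp(\Delta^{O(1)}h)$. By (2.1), the number $E$ of Lemma 1.3 is bounded, and so is the class number $\kappa$ of $k$.

A vertical prime $\mathfrak p$ lies above a maximal ideal $\mathfrak l$ of $\mathcal O_k$, and $\operatorname{ord}_{\mathfrak p}=e_{\mathfrak p}\operatorname{ord}_{\mathfrak l}$ on $k$. Lemma 1.2, applied to the residue characteristic, gives $e_{\mathfrak p}\le\Delta^{O(1)}h$. Since $\log\operatorname{lcm}(1,\dots,j)=O(j)$, the least common multiple $e$ of all the $e_{\mathfrak p}$ is bounded.

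Let $S$ be the set of those $\mathfrak l$ that lie below no $\mathfrak p$. Then $\tilde A^*\cap k^*$ is the group of $S$-units of $k$. As $\tilde A[1/a]$ is finite over $\mathcal O_k[1/a][t]$, every $\mathfrak l\in S$ divides $a$. Therefore

$$\sum_{\mathfrak l\in S}\log\mathrm N\mathfrak l\le\Delta^{O(1)}h. \tag{4.2}$$

Let $\Lambda_1\subset\mathbb Z^l$ be the lattice defined by the conditions

- $\operatorname{ord}_{\mathfrak p}u^b=0$ for $\mathfrak p$ horizontal,
- $e_{\mathfrak p'}\operatorname{ord}_{\mathfrak p}u^b=e_{\mathfrak p}\operatorname{ord}_{\mathfrak p'}u^b$ for vertical $\mathfrak p,\mathfrak p'$ above the same $\mathfrak l$.

By (4.1) and Lemma 1.1, it has a bounded basis. The image $\Lambda_2$ of $\tilde A^*$ in $\mathbb Z^l$ is contained in $\Lambda_1$.

For $b\in e\Lambda_1$, the divisor of $u^b$ on $\operatorname{Spec}\tilde A$ is the pull-back of a fractional ideal of $k$. The $\kappa$-th power of this ideal is principal, so $\kappa e\Lambda_1\subset\Lambda_2$. Hence $\Lambda_2$ also has a bounded basis.

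Let $b$ belong to this basis, and choose $c\in k^*$ with $cu^b\in\tilde A^*$. For $\mathfrak l\notin S$ and $\mathfrak p$ above $\mathfrak l$, we have $\operatorname{ord}_{\mathfrak l}c=-\operatorname{ord}_{\mathfrak p}(u^b)/e_{\mathfrak p}$. After multiplying $c$ by an $S$-unit, we may assume $0\le\operatorname{ord}_{\mathfrak l}c<\kappa$ for $\mathfrak l\in S$. By (4.1) and (4.2), the sum $\sum_{\mathfrak l}|\operatorname{ord}_{\mathfrak l}c|\log\mathrm N\mathfrak l$ is then bounded. Lemma 1.3 allows us to take $c$ of bounded height. By Main Lemma 2.3 and (4.1), $cu^b$ has bounded size.

The kernel of $\tilde A^*\to\Lambda_2$ is the group of $S$-units. It is generated by $\mathcal O_k^*$ and the $S$-units whose orders all lie in $[0,\kappa]$. By (4.2), Lemma 1.3 and Main Lemma 2.3, it too has generators of bounded size. This proves the first assertion.

Now assume that $A$ is normal. Write a generator as $G/G'$, where $G,G'$ and the $f_i$ have size at most a bounded number $\sigma$. Then $G\in(G',f_1,\dots,f_m)$. By Aschenbrenner's theorem [Asc], in the form of [EG1, Prop. 2.5], this membership has a certificate

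$$G=g_0G'+g_1f_1+\dots+g_mf_m$$

with integer polynomials $g_i$ of size at most $(2\sigma)^{\exp O(r\log r)}$. Since $\exp O(r\log r)\le\Delta^{O(1)}$, the representative $g_0$ has bounded size. The same argument applies to $G'/G$. ∎

## 5. Algorithms

In this chapter we remove the assumptions of normality and of characteristic zero. We use the standard algorithms for ideals of $\mathbb Z[Z_1,\dots,Z_r]$: membership, elimination, quotients, radicals and minimal primes [GTZ], [Asc]. In particular, we can present the subring generated by finitely many elements of a given ring.

We also use Noskov's lemma [Nos], [BCR, Prop. 2.4]: *the multiplicative relations among finitely many given units of a finitely generated ring can be computed.*

### 5.1. Descent along finite extensions

The next argument adapts to units the factorization of a finite morphism by successive equalizers, which goes back to Grothendieck [Gro].

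**Proposition 5.1.** *Let $R\subset R'$ be given finitely generated rings. Let $\Gamma\subset R'^*$ be given by finitely many generators. Assume that $R^*\subset\Gamma$ and that all elements of $\Gamma$ are integral over $R$. Then generators of $R^*$ can be computed.*

*Proof.–* We begin with an observation:

> $(**)$ If $R\subset R''$ is finite and $b\otimes1=1\otimes b$ in $R''\otimes_RR''$ for all $b\in R''$, then $R''=R$.

Indeed, the hypothesis gives $b\otimes b'=bb'\otimes1$. So $M=R''/R$ satisfies $M\otimes_RM=0$, and $M=0$ by Nakayama's lemma.

Set $\Gamma_0=\Gamma$, and define

$$R_j=R[\Gamma_j],\qquad \Gamma_{j+1}=\ker\bigl(\Gamma_j\to(R_j\otimes_RR_j)^*,\ u\mapsto u\otimes u^{-1}\bigr).$$

Each $R_j$ is finite over $R$, and each $\Gamma_j$ contains $R^*$. From generators of $\Gamma_j$ we compute a presentation of $R_j\otimes_RR_j$. Noskov's lemma then gives generators of $\Gamma_{j+1}$.

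We stop when all generators of $\Gamma_j$ map to $1$. In that case $(**)$ gives $R_j=R$, hence $\Gamma_j=R^*$. Representatives in $R$ of the generators are found by enumeration.

It remains to prove that we do stop. The supports of the modules $R_j/R$ form a decreasing sequence of closed sets, which is eventually constant. Suppose the limit is not empty, and let $\mathfrak q$ be one of its generic points. For large $j$ the modules $(R_j/R)_{\mathfrak q}$ have finite length, so eventually $(R_{j+1})_{\mathfrak q}=(R_j)_{\mathfrak q}$. Every $b\in R_{j+1}$ satisfies $b\otimes1=1\otimes b$ in $R_j\otimes_RR_j$. Applying $(**)$ over $R_{\mathfrak q}$ gives $(R_j/R)_{\mathfrak q}=0$, a contradiction. So $R_j=R$ for some $j$, and the procedure stops. ∎

### 5.2. Proof of Theorem 1

#### 5.2.1. Domains of characteristic zero

List the finitely many $u\in K^*$ that satisfy the size bound of Theorem 2. Keep those for which both $u$ and $u^{-1}$ are integral over $A$. This is decidable, because $u$ is integral exactly when $u^{-1}$ is a unit of $A[u^{-1}]$.

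The retained elements generate $\tilde A^*$. We apply Proposition 5.1 to this group, taking for $R'$ the ring obtained from $A$ by inverting their numerators and denominators.

#### 5.2.2. Domains of positive characteristic

Here no height estimate is needed. Let $A$ have characteristic $p$ and dimension $q$. If $q=0$, then $A$ is a finite field, so assume $q\ge1$.

Let $\overline V$ be a projective closure of $\operatorname{Spec}A$. By de Jong's theorem [dJ], there is a smooth integral projective scheme $X$ over $\mathbb F_p$ with a surjective, generically finite map to $\overline V$. We find one by enumerating the closed subschemes of the products $\mathbb P^N\times\overline V$ and testing these properties.

Let $X^\circ$ be the preimage of $\operatorname{Spec}A$, and let $D_1,\dots,D_s$ be the prime divisors in its complement. By properness, $\mathcal O(X^\circ)$ is finite over $A$. Its unit group $\Gamma$ consists of the functions whose divisor is a combination of the $D_i$.

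Intersection numbers of divisors and spaces of global sections on $X$ are computable; see [PTL] for such computations. Let $H$ be a hyperplane section. By the Hodge index theorem, $D=\sum m_iD_i$ is numerically trivial exactly when

$$D\cdot H^{q-1}=0\qquad\text{and, if }q\ge2,\qquad D\cdot D_i\cdot H^{q-2}=0\ \text{ for all }i.$$

So we can compute the lattice $\mathcal N$ of these divisors. A member $D$ of $\mathcal N$ is principal exactly when $H^0(X,\mathcal O(D))\ne0$, and a non-zero section then gives a function with divisor $-D$.

The numerically trivial classes form a finite group, since they are rational points of a scheme of finite type over a finite field [Kle, §6]. By successive trials we find a principal positive multiple of each basis vector of $\mathcal N$. We then test the finitely many cosets of the sublattice generated by these multiples. The functions obtained, together with the finitely many non-zero constants, generate $\Gamma$.

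We apply Proposition 5.1, with $R'$ the ring of a non-empty affine open subset of $X^\circ$.

#### 5.2.3. The general case

Compute the minimal primes $\mathfrak q_i$ of $R$, and generators of each $(R/\mathfrak q_i)^*$. The extension $R/\operatorname{nil}R\subset\prod_iR/\mathfrak q_i$ is finite, so Proposition 5.1 gives generators of $(R/\operatorname{nil}R)^*$. Any lifts of them to $R$ are units, and together with $1+\operatorname{nil}R$ they generate $R^*$. Noskov's lemma gives their relations. ∎

### 5.3. Proof of Corollary 4

Let $I_1,\dots,I_l$ be invertible ideals of a finitely generated domain $A$ with fraction field $K$. Write $I^b=\prod_jI_j^{b_j}$, and consider

$$R=\bigoplus_{b\in\mathbb Z^l}I^b\,T^b\subset K[T_1^{\pm1},\dots,T_l^{\pm1}].$$

This domain is generated over $A$ by the modules $I_jT_j$ and $I_j^{-1}T_j^{-1}$, so we can compute a presentation of it. Its units are monomials, and $cT^b$ is a unit exactly when $cA=I^b$. Therefore the multidegrees of the generators supplied by Theorem 1 generate the relations among the $I_j$ in $\operatorname{Pic}A$. For each relation $b$ we also obtain a generator of $I^b$.

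Finally, let $I$ be a non-zero ideal and choose $0\ne c\in I$. Then $I$ is invertible exactly when $I\,(cA:I)=cA$, which is decidable. If it is not invertible, it is not principal. If it is, we apply the preceding construction with $l=1$. ∎

## References

[Asc] M. Aschenbrenner, *Ideal membership in polynomial rings over the integers*, J. Amer. Math. Soc. 17 (2004).

[BPR] S. Basu, R. Pollack, M.-F. Roy, *Algorithms in real algebraic geometry*, 2nd ed., Springer, 2006.

[BCR] G. Baumslag, F. Cannonito, D. Robinson, *The algorithmic theory of finitely generated metabelian groups*, Trans. Amer. Math. Soc. 344 (1994).

[BB] Yu. Bilu, A. Borichev, *Remarks on Eisenstein's theorem*, J. Aust. Math. Soc. 94 (2013); arXiv:1112.2290.

[BG] V. Bosser, É. Gaudron, *Logarithmes des points rationnels des variétés abéliennes*, Canad. J. Math. 71 (2019).

[Bos] J.-B. Bost, *Périodes et isogénies des variétés abéliennes sur les corps de nombres*, Séminaire Bourbaki, exp. 795, Astérisque 237 (1996).

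[BGS] J.-B. Bost, H. Gillet, C. Soulé, *Heights of projective varieties and positive Green forms*, J. Amer. Math. Soc. 7 (1994).

[CVZ] J. Chen, S. Vemulapalli, L. Zhang, *Computing unit groups of curves*, J. Symbolic Comput. 104 (2021).

[dJ] A. J. de Jong, *Smoothness, semi-stability and alterations*, Publ. Math. IHÉS 83 (1996).

[Del] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).

[Dim] A. Dimca, *Singularities and topology of hypersurfaces*, Springer, 1992.

[EG1] J.-H. Evertse, K. Győry, *Effective results for unit equations over finitely generated integral domains*, Math. Proc. Cambridge Philos. Soc. 154 (2013); arXiv:1107.5756.

[EG2] J.-H. Evertse, K. Győry, *Unit equations in Diophantine number theory*, Cambridge Univ. Press, 2015.

[FGP] P. Faccin, W. de Graaf, W. Plesken, *Computing generators of the unit group of an integral abelian group ring*, arXiv:1301.1770.

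[Ful] W. Fulton, *Intersection theory*, Springer, 1984.

[GR] É. Gaudron, G. Rémond, *Polarisations et isogénies*, Duke Math. J. 163 (2014).

[GTZ] P. Gianni, B. Trager, G. Zacharias, *Gröbner bases and primary decomposition of polynomial ideals*, J. Symbolic Comput. 6 (1988).

[Gro] A. Grothendieck, *Technique de descente et théorèmes d'existence en géométrie algébrique I*, Séminaire Bourbaki, exp. 190 (1959).

[Kle] S. Kleiman, *The Picard scheme*, in: Fundamental algebraic geometry, Amer. Math. Soc., 2005.

[KW] M. Kreuzer, F. Walsh, *Computing the unit group of a commutative finite $\mathbb Z$-algebra*, arXiv:2405.07002.

[KPS] T. Krick, L. M. Pardo, M. Sombra, *Sharp estimates for the arithmetic Nullstellensatz*, Duke Math. J. 109 (2001).

[Len] H. W. Lenstra, Jr., *Algorithms in algebraic number theory*, Bull. Amer. Math. Soc. 26 (1992).

[Mas] D. W. Masser, *Linear relations on algebraic groups*, in: New advances in transcendence theory, Cambridge Univ. Press, 1988.

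[Nos] G. A. Noskov, *Conjugacy problem in metabelian groups*, Math. Notes 31 (1982).

[PTL] B. Poonen, D. Testa, R. van Luijk, *Computing Néron–Severi groups and cycle class groups*, Compos. Math. 151 (2015).

[Roq] P. Roquette, *Einheiten und Divisorklassen in endlich erzeugbaren Körpern*, Jber. Deutsch. Math.-Verein. 60 (1958).
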